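\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}

\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cC}{\mathcal C}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Sj}{\mathfrak S_j}
\newcommand{\dd}{\mathrm d}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\renewcommand{\leq}{\leqslant}
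\renewcommand{\geq}{\geqslant}

\title[Enveloping algebras of vector fields]{Enveloping algebras of vector fields: just infinite growth and the ascending chain condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Witt algebra, Virasoro algebra, Lie algebras of Cartan type, Gelfand-Kirillov dimension, ascending chain condition}
\subjclass[2020]{Primary: 16S30, 17B66, 16P90; Secondary: 17B68, 16P70}

\begin{document}

\begin{abstract}
Let $\h$ be a subalgebra of finite codimension in the Lie algebra of vector fields on a smooth connected affine variety, or in a Lie algebra of Cartan type, in characteristic zero. We show that $U(\h)$ has just infinite Gelfand-Kirillov (GK-) dimension and satisfies the ascending chain condition on two-sided ideals. The first statement extends a theorem of Iyudu and Sierra, and settles their question on simple graded Lie algebras of polynomial growth. The second is new already for the Witt and positive Witt algebras, holds also for the Virasoro algebra, and proves a conjecture of Petukhov and Sierra.

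For the Witt algebra and in the Cartan cases, we show further that proper quotients have integer GK-dimension. We also prove a conjecture of Feigin, Kanel-Belov and Khoroshkin on tensor products of modules of tensor fields.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\K$ is a field of characteristic zero. The \emph{Witt algebra} $W=\Der\K[t,t^{-1}]$ has basis $e_i=t^{i+1}\partial_t$, $i\in\mathbb Z$. The $e_i$ with $i\geq1$ span the \emph{positive Witt algebra} $W_+$, and the \emph{Virasoro algebra} $\Vir$ is the nontrivial extension of $W$ by a central element $c$.

The enveloping algebras of these Lie algebras are neither left nor right Noetherian \cite{SW}, but their two-sided ideals are large. An algebra has \emph{just infinite GK-dimension} if its GK-dimension is infinite and that of its quotient by any nonzero ideal is finite. Iyudu and Sierra \cite[Theorem~1.2]{IS} proved that $U(W_+)$, $U(W)$ and $U(\Vir)/(c-\kappa)$, for $\kappa\in\K$, have this property. They asked which other simple graded Lie algebras of polynomial growth share it. Biswal and Sierra \cite{BS} showed that loop algebras do, which left the Lie algebras of Cartan type.

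Finite GK-dimension of the quotients does not control chains of ideals, except for completely prime ones. The central problem here has been the following.

\begin{conjecture}\label{conj}
{\rm(\cite[Conjecture~1.3]{PS})} The two-sided ideals of $U(W_+)$ satisfy the ascending chain condition (ACC).
\end{conjecture}

The same has been conjectured for $U(W)$; see \cite[Introduction]{FKK}. The ACC is known for ideals of $U(W_+)$ generated by quadratic elements \cite{PS}, for radical Poisson ideals of the symmetric algebras of all simple graded Lie algebras of polynomial growth \cite{LS}, and for the images of the orbit homomorphisms of $U(W)$ \cite{Pham}. It fails for loop algebras \cite{PSloop}. Recently, Pham and Tan \cite{PT} proved that $U(\Vir)/(c-\kappa)$ is simple for $\kappa\neq0$, and Petukhov \cite{Pet} proved that each nonzero ideal of $U(W)$ contains all values on $W$ of some standard polynomial. The ACC for $U(W)$ is recorded as open in \cite{Pet}.

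We settle both problems, for a much larger class of Lie algebras. Let $X$ be a smooth, geometrically connected affine variety of dimension $d\geq1$, with coordinate ring $\cO$, and put $\Theta=\Der\cO$. Let $\g$ be one of the following:
\begin{itemize}
\item the Lie algebra $\Theta$, written $\mathbf W_d$ when $X=\mathbb A^d$;
\item for $X=\mathbb A^d$, the Lie algebra $\mathbf S_d$ ($d\geq2$), $\mathbf H_d$ ($d$ even) or $\mathbf K_d$ ($d\geq3$ odd) of divergence-free, Hamiltonian or contact polynomial vector fields.
\end{itemize}
The algebras $\mathbf W_d,\mathbf S_d,\mathbf H_d,\mathbf K_d$ are those of \emph{Cartan type}. Let $\h\subseteq\g$ be any subalgebra of finite codimension. For a $2$-cocycle $\omega:\Lambda^2\h\to\K$, let $U_\omega(\h)$ be the algebra generated by $\h$ with relations $\xi\eta-\eta\xi=[\xi,\eta]+\omega(\xi,\eta)$. The algebras $U(W_+)$, $U(W)$ and $U(\Vir)/(c-\kappa)$ are all of this form.

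\begin{theorem}\label{ithm:U}
{\rm(See Theorems~\ref{thm:ACC}, \ref{thm:growth} and \ref{thm:integer}.)}
\begin{enumerate}
\item The algebra $U_\omega(\h)$ has just infinite GK-dimension.
\item The two-sided ideals of $U_\omega(\h)$ satisfy the ACC, as do those of the enveloping algebra of any finite-dimensional central extension of $\h$. This includes $U(W_+)$, $U(W)$ and $U(\Vir)$, so Conjecture~\ref{conj} is true.
\item If $\h=W$, or if $\g$ is of Cartan type, then the quotient of $U_\omega(\h)$ by any nonzero proper ideal has integer GK-dimension.
\end{enumerate}
\end{theorem}

We have not proved part (3) for general $X$. The Poisson counterpart of parts (1) and (2) is:

\begin{theorem}\label{ithm:S}
{\rm(See Theorems~\ref{thm:S} and \ref{thm:growth}.)}
The Poisson ideals of $S(\h)$ satisfy the ACC, and the quotient of $S(\h)$ by any nonzero Poisson ideal has finite GK-dimension.
\end{theorem}

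Together with \cite{BS} and Mathieu's classification \cite{Mathieu}, Theorem~\ref{ithm:U} shows that $U(\mf k)$ has just infinite GK-dimension for \emph{every} infinite-dimensional simple graded Lie algebra $\mf k$ of polynomial growth (Corollary~\ref{cor:Mathieu}). We also prove:

\begin{theorem}\label{ithm:T}
{\rm(See Corollary~\ref{cor:FKK}.)}
Any finite tensor product of modules of tensor fields on $X$ is a Noetherian $\h$-module, and $\dim H_p(\h,\K)<\infty$ for all $p$.
\end{theorem}

Feigin, Kanel-Belov and Khoroshkin \cite{FKK} proved this for $\g=\mathbf W_d$, proved the Noetherian property for $\h=W$, and conjectured the statement for $\g=\Theta$ and general $X$. See also \cite{SST} for tensor powers of $\cO$ on affine space, and \cite{HK} for the cohomology of $\Theta$.

\vspace{1em}
\noindent{\bf Methods:}
We view an element of $S^j(\g)$ as a field on $X^j$. Away from the diagonals, vector fields move the $j$ points independently. In Section~\ref{sec:tensor} this gives, by induction on $j$, a version of Theorem~\ref{ithm:T} with coefficients in a commutative Noetherian ring. Separating points and then applying the Artin-Rees lemma is the strategy of \cite{FKK}. To make it work for all $\g$, and with coefficients, we combine it with a several-point form of the cover construction of Billig and Futorny \cite{BF}.

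The main difficulty is to treat all symmetric powers at once. We show that every nonzero Poisson ideal contains an ideal $H_r$ of Hankel determinants. This is a higher-dimensional relative of the cofinal families of ideals in \cite{Pet,PSloop}. In Section~\ref{sec:Hankel} we cover $H_r/H_{r+1}$ using a module on which symmetric functions of $r$ points act, following the Razmyslov-Zubrilin trace construction from PI theory \cite{Zubrilin}. A Cayley-Hamilton identity makes this module finite over a finitely generated commutative algebra, which gives polynomial growth. The same algebra serves as the ring of coefficients for Section~\ref{sec:tensor}, and the ACC follows by induction on $r$.

\vspace{1em}
\noindent{\bf Notation:}
The symbols $X,\cO,\Theta,\g,\h$ keep their meanings throughout, and $x_1,\dots,x_n$ are algebra generators of $\cO$. Unmarked tensor, symmetric and exterior powers are over $\K$. A superscript $(a)$ places a function, ideal or operator in the $a$-th tensor factor. The ideal $\cI_{ab}$ is generated by all $f^{(a)}-f^{(b)}$ with $f\in\cO$, and $\cI=\cI_{12}\subset\cO\otimes\cO$. All our results descend from extension fields, so in the proofs we assume that $\K$ is algebraically closed and uncountable.

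\section{Vector fields and their modules}\label{sec:prelim}

This section collects what we need to know about $\g$. It is classical that $\g$ is simple (for $\Theta$ see \cite{BF2}) and that $\cO\g=\Theta$.

A linear map of $\cO$-modules has \emph{order $<s$} if any $s$ successive commutators with elements of $\cO$ kill it. A multilinear map is \emph{differential} if it has bounded order in each argument. Compositions of such maps are differential. We use the following standard facts, which persist after extending scalars to a commutative algebra.
\begin{itemize}
\item[(D1)] If $\delta:T\to T'$ has order $<s$, then $\delta(\mf c^{m+s}T)\subseteq\mf c^mT'$ for any ideal $\mf c$.
\item[(D2)] If $\delta$ has order $<s$, then $t\otimes f\mapsto f\delta(t)$ kills $\cI^s(T\otimes\cO)$.
\item[(D3)] A differential map $T_1\otimes\dots\otimes T_k\to T'$ kills $\cI_{ab}^s(T_1\otimes\dots\otimes T_k)$ for $s\gg0$.
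\end{itemize}

An irreducible rational representation of $\mathrm{GL}_d$ determines a bundle associated to the tangent bundle of $X$. Its sections, with the Lie derivative, form a \emph{module of tensor fields}. A \emph{natural module} is an $\cO$-module $T$ with a differential action of $\Theta$, satisfying $\xi(ft)=\xi(f)t+f\xi t$, which has a finite filtration by $\cO$- and $\Theta$-submodules whose factors are modules of tensor fields. If $T$ and $T'$ are natural, then so is
\[
T\boxtimes_sT'=(T\otimes T')/\cI^s(T\otimes T'),
\]
where $\cO$ acts on the first factor. Indeed, the $\cI$-adic filtration has factors $T\otimes_\cO T'\otimes_\cO S^i_\cO(\Omega^1)$. Let $\cC$ be the class of $\g$-module subquotients of finite direct sums of tensor products (over $\K$) of natural modules. It is closed under tensor products.

\begin{lemma}\label{lem:V}
There are a natural module $V$, a $\g$-equivariant differential operator $\pi:V\to\Theta$ with image $\g$, and an ideal $\fa_0\subseteq\cO$ of finite codimension such that $\pi(\fa_0V)\subseteq\h$.
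\end{lemma}

\begin{proof}
Ignore $\h$ at first. For $\Theta$, take the identity map. For $\mathbf S_d$, take $V=\Omega^{d-2}$, and let $\pi(\phi)$ be the field whose contraction with the volume form is $\dd\phi$. For $\mathbf H_d$, take $V=\cO$ and send a function to its Hamiltonian field. For $\mathbf K_d$, take $V=\Theta$, and let $\pi(\xi)$ be the unique contact field on which the contact form has the same value as on $\xi$.

For large $s$, the rule $\pi_1(v\otimes w)=[\pi v,\pi w]$ defines an equivariant differential operator on $V_1=V\boxtimes_sV$, with image $[\g,\g]=\g$. The kernel $\h'$ of $\h\to\End(\g/\h)$ has finite codimension, and hence so does $V'=\pi^{-1}(\h')$ in $V$. The image $V_1'$ of $V\otimes V'$ in $V_1$ is an $\cO$-submodule, and $\pi_1(V_1')\subseteq\h$.

The fibre of $V_1$ at a point $x$ is $V/\mf m_xV\otimes V/\mf m_x^sV$. So $V_1'$ spans this fibre unless some nonzero functional on $V$ kills $V'+\mf m_x^sV$. Such functionals at distinct points are linearly independent, by the Chinese remainder theorem, and so they exist for only finitely many $x$. Thus $V_1/V_1'$ has finite support, and $(V_1,\pi_1)$ is as required.
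\end{proof}

Fix $V,\pi,\fa_0$. For a natural module $T$, choose $s$ so large that
\[
\mu:\wh T=V\boxtimes_sT\longrightarrow T,\qquad \mu(v\otimes t)=\pi(v)t,
\]
is well defined. This is an equivariant differential operator. For a $\g$-submodule $M\subseteq T$, let $\wh M$ be the image of $V\otimes M$ in $\wh T$. It is stable under both $\cO$ and $\g$, and $\mu(\wh M)=\g M$.

\begin{lemma}\label{lem:length}
Every natural module $T$ has finite length as a $\g$-module.
\end{lemma}

\begin{proof}
We may take $T$ to be a module of tensor fields. Note that a finitely generated $\cO$-module with a compatible $\g$-action is locally free, because its Fitting ideals are stable under $\cO\g=\Theta$.

Suppose that $\g$ is $\mathbf S_d$, $\mathbf H_d$ or $\mathbf K_d$. Let $\mf s\subset\g$ be, respectively, $\mf{sl}_d$, $\mf{sp}_d$, or the span of the weighted Euler field. Then $T$ is a semisimple $\mf s$-module, and $\dim T^{\mf s}<\infty$. (In the first two cases, $T$ is the tensor product of $\cO$ with a finite-dimensional module, and the homogeneous components of $\cO$ are irreducible of unbounded dimension.) In a strictly increasing chain of submodules $M_i$, the module $\wh M_i$ grows at no more than $\operatorname{rk}\wh T$ steps. At any other step $\g M_{i+1}=\g M_i$, so $M_{i+1}/M_i$ is trivial, and there are at most $\dim T^{\mf s}$ such steps.

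Now let $\g=\Theta$. This case is essentially in \cite{BNZ}, and we give a short proof. Write $L_\xi$ for the action of $\xi$. Then $L_{f\xi}=fL_\xi+A$, where $A$ is the action on $T$ of $\dd f\otimes\xi\in\End_\cO(\Omega^1)$. Since the fibres of $T$ are irreducible, $T$ has no nonzero proper subspace stable under both $\cO$ and $\Theta$. Expanding gives
\[
L_{f^2\xi}L_\xi-2L_{f\xi}^2+L_\xi L_{f^2\xi}=2\bigl(\xi(f)A-A^2\bigr).
\]
Let $\mathcal B\subseteq\End_\cO(T)$ be the span of these operators, for all $f$ and $\xi$. It is stable under $\Theta$. It is also an $\cO$-module, since replacing $\xi$ by $g\xi$ multiplies the right side by $g^2$, and squares span $\cO$.

If $\mathcal B\neq0$, then the common kernel of $\mathcal B$ is zero. For any nonzero $\Theta$-submodule $M$ we therefore have $T=\mathcal BM\subseteq M$, so $T$ is simple.

If $\mathcal B=0$, then each diagonal matrix unit acts on a fibre as an idempotent. All weights then have entries in $\{0,1\}$, and so $T=\Omega^p$ for some $p$. Let $M\neq0$ be a submodule of $\dd\Omega^{p-1}$. The contractions $\iota_\xi\phi$, for $\xi\in\Theta$ and $\phi\in M$, span a nonzero subspace of $\Omega^{p-1}$ stable under $\cO$ and $\Theta$, so they span $\Omega^{p-1}$. As $\dd\iota_\xi\phi=L_\xi\phi\in M$, we get $M=\dd\Omega^{p-1}$. Thus each module of exact forms is simple or zero. Since the de Rham cohomology of $X$ is finite-dimensional \cite{Groth}, $\Omega^p$ has finite length.
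\end{proof}

Simple $\g$-modules have countable dimension, and so only scalar endomorphisms. Hence a tensor product $L=L_1\otimes\dots\otimes L_j$ of simple $\g$-modules is a simple $U(\g)^{\otimes j}$-module, and for any vector space $F$ the submodules of $F\otimes L$ are the $F'\otimes L$ with $F'\subseteq F$. Lemma~\ref{lem:length} now gives:

\begin{corollary}\label{cor:length}
Let $F$ be a finitely generated module over a commutative Noetherian algebra $R$, and let $T$ be natural. Then $F\otimes T^{\otimes j}$ is Noetherian over $R\otimes U(\g)^{\otimes j}$. Each of its subquotients has a finite filtration with factors $F'\otimes L_1\otimes\dots\otimes L_j$, where $F'$ is a finitely generated $R$-module and the $L_a$ are composition factors of $T$. \qed
\end{corollary}

\section{Tensor products of natural modules}\label{sec:tensor}

Let $R$ be a commutative Noetherian $\K$-algebra, and let $\fa$ be an ideal of $R\otimes\cO$ such that $(R\otimes\cO)/\fa$ is a finitely generated $R$-module. Put
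\[
\fl_N=\pi\bigl(\fa^N(R\otimes V)\bigr)\subseteq R\otimes\g .
\]
For an $R$-module $F$ and a $\g$-module $E$, the Lie algebra $R\otimes\g$ acts $R$-linearly on $F\otimes E$. This section is devoted to the following result.

\begin{theorem}\label{thm:tensor}
Let $F$ be a finitely generated $R$-module, let $E\in\cC$, and let $N\geq1$. Then the $\fl_N$-stable $R$-submodules of $F\otimes E$ satisfy the ACC.
\end{theorem}

We are free to increase $N$. By (D1) we may assume that $\fl=\fl_N$ lies in $\fa(R\otimes\Theta)$, and so preserves $\fa$. In this section, \emph{submodule} and \emph{Noetherian} refer to $\fl$-stable $R$-submodules.

Fix a natural module $T$ and $j\geq1$, and put
\[
Y=F\otimes T^{\otimes j},\qquad \wh Y=F\otimes\wh T^{\otimes j},\qquad B=R\otimes\cO^{\otimes j},\qquad \fb=\prod_{a<b}\cI_{ab}\prod_a\fa^{(a)}.
\]
Then $\wh Y$ is a finitely generated module over the Noetherian ring $B$, and the ideal $\fb\subseteq B$ is stable under $\fl$ and the symmetric group $\Sj$. Write $V_j=R\otimes V^{\otimes j}$. Working factor by factor, we have maps
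\[
\psi:V_j\otimes_RY\longrightarrow\wh Y,\qquad \mu:\wh Y\longrightarrow Y.
\]
Both commute with $\Sj$ and with all $\xi^{(a)}$ for $\xi\in\g$, and $\psi$ is $B$-linear in its first argument.

For a submodule $M\subseteq Y$, put $\wh M=\psi(V_j\otimes_RM)$, which is an $\fl$-stable $B$-module. Let $M^+$ be the $R\otimes U(\g)^{\otimes j}$-module generated by $M$. Finally, put $\Sigma=\sum_{\sigma\in\Sj}\sigma$, and define the $R$-linear map $\rho:V_j\to R\otimes U(\g)$ by
\[
\rho(v_1\otimes\dots\otimes v_j)=\pi(v_1)\cdots\pi(v_j).
\]

\begin{lemma}\label{lem:separate}
For $m\gg0$ and $\Phi\in\fb^mV_j$, the element $\rho(\Phi)$ is a sum of products of elements of $\fl$. It kills $F\otimes T^{\otimes k}$ for $k<j$, and
\[
\rho(\Phi)y=\Sigma\mu\psi(\Phi\otimes y)\qquad\text{for all }y\in Y^{\Sj}.
\]
\end{lemma}

\begin{proof}
The first claim holds once $m\geq N$. On $F\otimes T^{\otimes k}$, for $k\leq j$, the Leibniz rule writes $\rho(\Phi)$ as a sum over maps $\{1,\dots,j\}\to\{1,\dots,k\}$, which record the factor on which each vector field acts. If $a\neq b$ have the same image, the corresponding term vanishes on $\cI_{ab}^mV_j$ for large $m$, by (D3). Only injective maps remain. There are none if $k<j$. If $k=j$, the permutation $\sigma$ contributes $\sigma\mu\psi(\Phi\otimes\sigma^{-1}y)$.
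\end{proof}

\begin{lemma}\label{lem:saturate}
For any submodule $M\subseteq Y$ there is an $m$ with $\fb^m\wh{M^+}\subseteq\wh M$.
\end{lemma}

\begin{proof}
Let $Z\subseteq\wh Y$ consist of the elements which some power of $\fb$ multiplies into $\wh M$. This is an $\fl$-stable $B$-module. We claim that it is stable under each $\pi(v)^{(a)}$.

Consider the module $V\otimes B$ over $\cO\otimes B$, numbering the new factor $0$. For $w=\sum v_k\otimes\phi_k$ in this module, define operators on $\wh Y$ by
\[
\nabla_b(w)=\sum_k\phi_k\,\pi(v_k)^{(b)},\qquad 1\leq b\leq j.
\]
By (D2) there is an $s$ such that $\nabla_b$ vanishes on $\cI_{0b}^s(V\otimes B)$ for all $b$. Put $\mf c=(\fa^{(0)})^N\prod_{b\neq a}\cI_{0b}^s$. Modulo $\cI_{0a}$, this ideal contains a power of $\fb$. Hence $\fb^m\subseteq\mf c+\cI_{0a}^s$ for some $m$.

Given $\phi\in\fb^m$, choose $\phi'\in\mf c$ congruent to $\phi$ modulo $\cI_{0a}^s$, and put $w=\phi'(v\otimes1)$. Then
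\[
\sum_b\nabla_b(w)=\phi\,\pi(v)^{(a)}.
\]
The left side is a $B$-linear combination of elements of $\fl$, since $w\in(\fa^{(0)})^N(V\otimes B)$. Thus $\fb^m\pi(v)^{(a)}Z\subseteq Z$, and the claim follows.

By the claim and the equivariance of $\psi$, the set $\{y\in Y:\psi(V_j\otimes y)\subseteq Z\}$ is an $R\otimes U(\g)^{\otimes j}$-module. It contains $M$, and so $\wh{M^+}\subseteq Z$. As $Z$ is finitely generated over $B$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
It is enough to treat $E=T_1\otimes\dots\otimes T_j$ with the $T_a$ natural. We induct on $j$, for all $F$ and $N$ at once, the case $j=0$ being clear. Put $T=\bigoplus T_a$. Then $\Sigma$ embeds $F\otimes E$ in $Y^{\Sj}$, so consider a chain $M_1\subseteq M_2\subseteq\cdots$ of submodules of $Y^{\Sj}$.

By Corollary~\ref{cor:length}, after discarding finitely many terms, all $M_i^+$ are equal to one module $M^+$. Put $Z=\mu(\fb^m\wh{M^+})$, which is $\Sj$-stable. For large $m$, Lemmata~\ref{lem:separate} and \ref{lem:saturate} give $Z^{\Sj}=\Sigma Z\subseteq M_1$. So $M_i\cap Z$ is independent of $i$, and it suffices to prove that $M^+/Z$ is Noetherian. We use the intermediate module $Z'=\mu(\wh{M^+})=\g^{(1)}\cdots\g^{(j)}M^+$.

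Filter $M^+/Z'$ as in Corollary~\ref{cor:length}. Each nonzero factor $F'\otimes L_1\otimes\dots\otimes L_j$ is killed by $\g^{(1)}\cdots\g^{(j)}$, so one of its $L_a$ is the trivial module $\K$. By induction, $M^+/Z'$ is Noetherian.

The module $Z'/Z$ is a quotient of $\wh{M^+}/\fb^m\wh{M^+}$. Let $\mf c$ range over the factors $\cI_{ab}$ and $\fa^{(a)}$ of $\fb$. Applying the Artin-Rees lemma to each in turn, we find $k$ with
\[
\wh{M^+}\cap\bigcap_{\mf c}\mf c^k\wh Y\subseteq\fb^m\wh{M^+}.
\]
So $Z'/Z$ is a subquotient of $\bigoplus_{\mf c}\wh Y/\mf c^k\wh Y$. Now
\[
\wh Y/\cI_{ab}^k\wh Y\cong F\otimes(\wh T\boxtimes_k\wh T)\otimes\wh T^{\otimes(j-2)},\qquad
\wh Y/(\fa^{(a)})^k\wh Y\cong F'\otimes\wh T^{\otimes(j-1)},
\]
where $F'=(F\otimes\wh T)/\fa^k(F\otimes\wh T)$. The first module is Noetherian by induction. So is the second: $F'$ is finitely generated over $R$, and by (D1) it is killed by $\fl_{N'}$ for $N'\gg N$.
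\end{proof}

\section{Hankel ideals}\label{sec:Hankel}

Let $Q$ be a finitely generated $\cO$-module, and let $S=S(Q)$ be its symmetric algebra over $\K$. We write $\langle q\rangle\in S$ for the generator corresponding to $q\in Q$. The \emph{Hankel ideal} $H_r=H_r(Q)$ of $S$ is generated by the determinants
\[
\Delta(\alpha,\beta)=\det\bigl(\langle f_aq_b\rangle\bigr)_{a,b=1}^r,\qquad \alpha=f_1\wedge\dots\wedge f_r\in\Lambda^r\cO,\quad\beta=q_1\wedge\dots\wedge q_r\in\Lambda^rQ.
\]
Thus $H_0=S$, and $H_{r+r'}\subseteq H_rH_{r'}$ by Laplace expansion. An \emph{$(S,\h)$-module} is an $S$-module with an action of $\h$ satisfying the Leibniz rule. We will prove:

\begin{theorem}\label{thm:Hankel}
Suppose that $Q$ is a $\g$-stable $\cO$-submodule of a natural module. Then $(S/H_r)\otimes E$ is a Noetherian $(S,\h)$-module for all $r\geq0$ and $E\in\cC$.
\end{theorem}

\subsection{Discriminants and traces}
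In this subsection there is no Lie algebra, and $\cO$ may be any commutative algebra generated by $x_1,\dots,x_n$. We identify $\Lambda^r\cO$ with the alternating tensors in $\cO^{\otimes r}$, so that $\Delta(\alpha,\beta)$ is the image in $S$ of $\alpha\cdot(q_1\otimes\dots\otimes q_r)$.

Given $j,m\geq1$ and monic polynomials $h_1,\dots,h_n\in\K[t]$, define
\begin{equation}\label{eq:D}
D_{\mathbf i}=\prod_{a=1}^j\Bigl(h_{i_a}\bigl(x_{i_a}^{(a)}\bigr)\prod_{b<a}\bigl(x_{i_a}^{(a)}-x_{i_a}^{(b)}\bigr)^m\Bigr)\in\cO^{\otimes j},\qquad\mathbf i\in\{1,\dots,n\}^j.
\end{equation}
For the next lemma in one variable, compare \cite[Lemma~3.1]{Pet}, which rests on \cite{NS}.

\begin{lemma}\label{lem:disc}
If an ideal $J$ of $S$ contains the image of $D_{\mathbf i}Q^{\otimes j}$ for every $\mathbf i$, then $J$ contains some $H_r$.
\end{lemma}

\begin{proof}
Take $r>\prod_i(\deg h_i+jm)$ and $\alpha_1,\dots,\alpha_j\in\Lambda^r\cO$. Arrange the factors of $\cO^{\otimes jr}$ in $j$ rows of length $r$, and put $\alpha_a$ in row $a$. We claim that $\alpha_1\cdots\alpha_j$ lies in the ideal generated by the copies of the $D_{\mathbf i}$ that use one position from each row.

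By induction on the rows, it suffices to prove the following. Choose positions $p_1,\dots,p_{a-1}$ in the first $a-1$ rows. Then $\alpha_a$ lies in the ideal generated by the elements
\[
h_i\bigl(x_i^{(p)}\bigr)\prod_{b<a}\bigl(x_i^{(p)}-x_i^{(p_b)}\bigr)^m,\qquad 1\leq i\leq n,\quad p\text{ in row }a.
\]
Let $B=\cO^{\otimes(a-1)}$, in the chosen positions. For fixed $p$ these elements are monic polynomials in the $x_i^{(p)}$ over $B$, so the quotient $G$ of $B\otimes\cO$ by them is generated by fewer than $r$ elements as a $B$-module. Hence $\Lambda_B^rG=0$, and the antisymmetrisation $\alpha_a$ vanishes in $G^{\otimes_Br}$. This proves the claim.

It follows that any product of $j$ Hankel determinants of size $r$ lies in $J$. So $H_{jr}\subseteq H_r^j\subseteq J$.
\end{proof}

Fix $r\geq0$, and let $P=(\cO^{\otimes r})^{\mf S_r}$. By Noether's theorem, $P$ is a finitely generated algebra and $\Lambda^r\cO$ is a finitely generated $P$-module. In characteristic zero, $P$ is generated by the elements $p_f=\sum_af^{(a)}$. For $q\in Q$, let $\iota_q$ be the $S$-linear contraction of $S\otimes\Lambda\cO$ with the functional $f\mapsto\langle fq\rangle$. Define
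\[
C=(S\otimes\Lambda^r\cO)\Big/\sum_{q\in Q}\iota_q(S\otimes\Lambda^{r+1}\cO).
\]
Extend $p_f$ to $\Lambda\cO$ as the derivation induced by multiplication by $f$. Then $\iota_qp_f-p_f\iota_q=\iota_{fq}$, and so $C$ is an $S\otimes P$-module. Since $\Delta(\alpha,\beta)=\iota_{q_r}\cdots\iota_{q_1}\alpha$, there is an $S$-linear surjection
\begin{equation}\label{eq:cover}
C\otimes\Lambda^rQ\longrightarrow H_r/H_{r+1},\qquad\alpha\otimes\beta\longmapsto\Delta(\alpha,\beta).
\end{equation}
Let $\mf x$ be the ideal of $P\otimes\cO$ generated by the characteristic polynomials
\[
\chi_i=\prod_{a=1}^r\bigl(1\otimes x_i-x_i^{(a)}\otimes1\bigr),\qquad1\leq i\leq n.
\]

\begin{lemma}\label{lem:trace}
Let $R$ be the image of $S\otimes P$ in $\End(C)$.
\begin{enumerate}
\item For $p\in P$, we have $p\,\Delta(\alpha,\beta)=\Delta(p\alpha,\beta)$ in $R$.
\item The map $P\otimes Q\to R$, $p\otimes q\mapsto p\langle q\rangle$, kills $\mf x(P\otimes Q)$.
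\item $R$ is a finitely generated algebra and $C$ is a finitely generated $R$-module.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $\iota_q$ is an odd derivation, so $\iota_q\theta\wedge\theta'=\pm\theta\wedge\iota_q\theta'$ in $C$ whenever the degrees of $\theta,\theta'$ add up to $r+1$. Moving $r$ contractions across in turn gives $\Delta(\alpha,\beta)\alpha'=\epsilon\Delta(\alpha',\beta)\alpha$ in $C$, with a sign $\epsilon$ depending only on $r$. Using this twice,
\[
p\,\Delta(\alpha,\beta)\alpha'=\epsilon\Delta(\alpha',\beta)\,p\alpha=\Delta(p\alpha,\beta)\alpha'.
\]

(2) Regard $\Lambda\cO\otimes\cO$ as the exterior algebra of $\cO\otimes\cO$ over its right factor, and let $\iota$ be contraction with the multiplication map $\cO\otimes\cO\to\cO$. Put $\gamma=1\otimes x_i-x_i\otimes1$. For $\alpha=f_1\wedge\dots\wedge f_r$ we have
\[
\theta:=\chi_i\cdot(\alpha\otimes1)=\gamma(f_1\otimes1)\wedge\dots\wedge\gamma(f_r\otimes1).
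\]
Each factor is killed by $\iota$, so $\theta=\iota(1\wedge\theta)$. Fix $q\in Q$. The linear map $\alpha'\otimes f\mapsto\langle fq\rangle\alpha'$ takes $\iota(\alpha'\otimes f)$ to $\iota_{fq}\alpha'$, and so takes $\theta$ to zero in $C$. Thus the image of $\chi_i\cdot(1\otimes q)$ in $R$ kills every $\alpha$, as required.

(3) The $P$-module $(P\otimes Q)/\mf x(P\otimes Q)$ is finitely generated, and by (2) its image generates $R$ over $P$. Finally, $\Lambda^r\cO$ generates $C$ over $R$.
\end{proof}

\begin{corollary}\label{cor:growth}
Let $\cO$ be a polynomial ring with its standard grading, and let $Q$ be graded in positive degrees. Then the Hilbert function of $S/H_r$ is bounded by a polynomial.
\end{corollary}

\begin{proof}
Here $R$ is connected graded, so the Hilbert function of $C$ is polynomially bounded by Lemma~\ref{lem:trace}(3). The same is true of $\Lambda^rQ$. Now use \eqref{eq:cover} and induction on $r$.
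\end{proof}

\subsection{The chain condition}

\begin{proof}[Proof of Theorem~\ref{thm:Hankel}]
The Lie algebra $\g$ acts on $S$, $P$ and $\Lambda\cO$, and $[\xi,\iota_q]=\iota_{\xi q}$. So $H_r$ is $\g$-stable, $\g$ acts on $R$ and $C$, and \eqref{eq:cover} is equivariant. We induct on $r$, the case $r=0$ being trivial. Assume the theorem for $r$. Since $\Lambda^rQ\in\cC$, the case $r+1$ will follow from \eqref{eq:cover} once we show that $C\otimes E$ is a Noetherian $(S,\h)$-module for every $E\in\cC$.

\smallskip
\noindent\emph{Step 1: $C\otimes E$ is a Noetherian $(R,\h)$-module.}
Let
\[
\eta=\sum_kp_k\otimes\xi_k\in\pi\bigl(\fa_0^N\mf x^N(P\otimes V)\bigr)\subseteq P\otimes\h.
\]
We claim that, for $N$ large and independent of $\eta$, the operator $\sum p_k\xi_k$ kills $C$. By (D1), $\sum p_k\otimes\xi_kq\in\mf x(P\otimes Q)$ for all $q\in Q$. By Lemma~\ref{lem:trace}(2), the derivation $s\mapsto\sum p_k\xi_k(s)$ from $S$ to $R$ is therefore zero. Next, each $\chi_i$ vanishes when its last tensor factor is identified with its $a$-th. So (D2) gives $\sum_kp_k\xi_k^{(a)}=0$ on $\cO^{\otimes r}$, for every $a$. Thus $\sum p_k\xi_k$ also kills $\Lambda^r\cO$, and the claim follows from the Leibniz rule.

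Consequently $\sum p_k\xi_k$ acts on $C\otimes E$ by $y\otimes e\mapsto\sum p_ky\otimes\xi_ke$. Let $\fa$ be the ideal of $R\otimes\cO$ generated by $\fa_0\mf x$. It contains a monic polynomial in each $x_i$, so the quotient by it is finite over $R$. We have shown that every $(R,\h)$-submodule of $C\otimes E$ is stable under the $R$-linear action of $\fl_N$ from Section~\ref{sec:tensor}. Theorem~\ref{thm:tensor}, with $F=C$, completes Step~1.

\smallskip
\noindent\emph{Step 2: passage from $R$ to $S$.}
Let $M_1\subseteq M_2\subseteq\cdots$ be $(S,\h)$-submodules of $C\otimes E$. By Step~1 we may assume that all $RM_i$ are equal to one module $Z$. By Lemma~\ref{lem:trace}(1),
\[
H_rZ\subseteq M_i\subseteq Z\qquad\text{for all }i.
\]
So it suffices to show that $Z/H_rZ$ is a Noetherian $(S,\h)$-module.

By Step~1, $Z$ is finitely generated as an $(R,\h)$-module. For large $k$, its generators lie in the image of $G=S^{\leq k}(Q)\otimes\Lambda^r\cO\otimes E$. Let $G'\subseteq G$ be the preimage of $Z$. It is an $\h$-submodule whose image generates $Z$ over $R$. Hence $Z/H_rZ$ is a quotient of
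\[
(S/H_r)\otimes P\otimes G'\ \subseteq\ (S/H_r)\otimes(P\otimes G).
\]
As $P\otimes G\in\cC$, this is Noetherian by the inductive hypothesis.
\end{proof}

\section{The symmetric algebra}\label{sec:S}

We can now prove the first half of Theorem~\ref{ithm:S}.

\begin{theorem}\label{thm:S}
The $\h$-stable ideals of $S(\g)$ satisfy the ACC. So do the Poisson ideals of $S(\h)$.
\end{theorem}

We use Section~\ref{sec:tensor} with $R=F=\K$, $\fa=\fa_0$ and $T=\Theta$. From now on $Q=\wh\g\subseteq\wh\Theta$. The map $\mu:Q\to[\g,\g]=\g$ is onto, and it extends to an equivariant surjection $\mu:S(Q)\to S(\g)$. For $w\in Q^{\otimes j}$ we write $\mu(w)$ for its image in $S^j(\g)$.

\begin{lemma}\label{lem:key}
Let $M$ be a nonzero $\h$-submodule of $S^j(\g)$, where $j\geq1$. There are elements $D_{\mathbf i}$ as in \eqref{eq:D} with the following property. For each $w\in D_{\mathbf i}Q^{\otimes j}$ there are finitely many $\Phi_k\in(\fa_0V)^{\otimes j}$ and $y_k\in M$ such that, for all $f\in\cO^{\otimes j}$,
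\[
\mu(fw)=\sum_k\rho(f\Phi_k)y_k,
\]
and each $\rho(f\Phi_k)$ lies in $U(\h)$ and kills $S^{<j}(\g)$.
\end{lemma}

\begin{proof}
Identify $S^j(\g)$ with the symmetric tensors, sending $\xi_1\cdots\xi_j$ to $\Sigma(\xi_1\otimes\dots\otimes\xi_j)$. Since $\g$ is simple, $M^+=\g^{\otimes j}$, and so $\wh{M^+}=Q^{\otimes j}$. Let $m_0\geq1$ be large enough for Lemma~\ref{lem:separate}. By Lemma~\ref{lem:saturate}, there is an $m$ with
\[
\fb^mQ^{\otimes j}\subseteq\fb^{m_0}\wh M=\psi(\fb^{m_0}V_j\otimes M).
\]
Choose monic $h_i$ with $h_i(x_i)\in\fa_0^m$. Then $D_{\mathbf i}\in\fb^m$, so $w=\sum\psi(\Phi_k\otimes y_k)$ with $\Phi_k\in\fb^{m_0}V_j$ and $y_k\in M$. Multiply by $f$ and apply Lemma~\ref{lem:separate}.
\end{proof}

\begin{proposition}\label{prop:cofinal}
Every nonzero $\h$-stable ideal $I$ of $S(\g)$ contains some $\mu(H_r)$.
\end{proposition}

\begin{proof}
Choose $j\geq1$ so that the projection $M$ of $I\cap S^{\leq j}(\g)$ to $S^j(\g)$ is nonzero. In Lemma~\ref{lem:key}, lift each $y_k$ to $g_k\in I\cap S^{\leq j}(\g)$. Then $\mu(w)=\sum\rho(\Phi_k)g_k\in I$. So Lemma~\ref{lem:disc} applies to $\mu^{-1}(I)$.
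\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:S}]
By Proposition~\ref{prop:cofinal}, a chain of nonzero $\h$-stable ideals of $S(\g)$ pulls back to a chain in some $S(Q)/H_r$. This stabilises by Theorem~\ref{thm:Hankel}, with $E=\K$. If $I$ is a Poisson ideal of $S(\h)$, then $IS(\g)$ is $\h$-stable and $IS(\g)\cap S(\h)=I$. This gives the second statement.
\end{proof}

\section{The universal enveloping algebra}\label{sec:U}

Here we prove parts (1) and (2) of Theorem~\ref{ithm:U}, and the rest of Theorem~\ref{ithm:S}. By the PBW theorem, the ordered monomials in a basis of $\h$ form a basis of $U_\omega(\h)$. The \emph{length} of a monomial is its number of factors.

\begin{theorem}\label{thm:ACC}
The two-sided ideals of $U_\omega(\h)$ satisfy the ACC. So do those of $U(\widetilde\h)$, for any extension $\widetilde\h$ of $\h$ by a finite-dimensional central ideal $\mf z$.
\end{theorem}

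\begin{proof}
For the length filtration, $\gr U_\omega(\h)=S(\h)$, and $\gr$ takes two-sided ideals to Poisson ideals and preserves strict inclusions. So Theorem~\ref{thm:S} applies.

For $U(\widetilde\h)$, give $\mf z$ length $0$. The associated graded ring is a polynomial ring $S(\h)[z_1,\dots,z_k]$, with $\h$ acting on the coefficients, and two-sided ideals give $\h$-stable ideals. The ideals of leading coefficients of an $\h$-stable ideal are $\h$-stable. So the usual proof of the Hilbert basis theorem gives the ACC.
\end{proof}

\begin{theorem}\label{thm:growth}
Let $A$ be $U_\omega(\h)$ or $S(\h)$, and let $I$ be a nonzero two-sided, respectively Poisson, ideal. Then $A$ has infinite GK-dimension and $A/I$ has finite GK-dimension.
\end{theorem}

\begin{proof}
The first claim follows from the PBW theorem, as $\dim\h=\infty$. For the second, we use a filtration that combines degree and length; compare \cite[Section~4.2]{IS}.

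Choose generators $q_1,\dots,q_l$ of $Q$. The map $Q\times Q\to Q$, $(q,q')\mapsto\mu(q)q'$, is differential. By Taylor's formula, there is a $c_0\geq0$ such that it sends $(x^\nu q_i,x^{\nu'}q_{i'})$ into the span of the $x^{\nu''}q_k$ with $|\nu''|\leq|\nu|+|\nu'|+c_0$. Let $Q_{\leq k}$ be the span of the $x^\nu q_i$ with $|\nu|+c_0\leq k$, and put $\g_{\leq k}=\mu(Q_{\leq k})$. These spaces are finite-dimensional, and $[\g_{\leq k},\g_{\leq k'}]\subseteq\g_{\leq k+k'}$. We call this the filtration by \emph{degree}. In the same way, for fixed $v\in V$, the operator $\ad\pi(x^\nu v)$ raises degree by at most $|\nu|$ plus a constant.

Take a basis of $\h$ adapted to the induced filtration, and let the degree of a monomial be the sum of the degrees of its factors. Reordering a monomial in $A$ increases neither degree nor length.

Choose $j\geq1$ so that the space $M\subseteq S^j(\h)$ of length $j$ parts of elements of $I$ of length $\leq j$ is nonzero. Apply Lemma~\ref{lem:key} to $M$ and to each of the finitely many elements
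\[
w=D_{\mathbf i}\cdot(q_{k_1}\otimes\dots\otimes q_{k_j}).
\]
Lift each $y_k$ to an element $g_k\in I$ of length $\leq j$. For each monomial $f$ in the $x_i^{(a)}$, the adjoint action gives an element
\[
g_{f,w}=\sum_k\rho(f\Phi_k)g_k\in I.
\]
It has length $\leq j$, and degree at most $\deg f+c_1$ for some $c_1\geq0$ independent of $f$ and $w$. Its length $j$ part is $\mu(fw)$, which has degree at most $e=\deg f+\deg D_{\mathbf i}+jc_0$.

Now filter $A$ by
\[
\text{weight}=\text{degree}+(c_1+1)\cdot\text{length}.
\]
This filtration has finite-dimensional pieces, and $\gr A=S(\gr\h)\subseteq S(\gr\g)$. The terms of $g_{f,w}$ of length $<j$ have weight at most
\[
\deg f+c_1+(c_1+1)(j-1)<e+(c_1+1)j.
\]
So the class of $g_{f,w}$ in weight $e+(c_1+1)j$ is the image of $f\,\overline D_{\mathbf i}\cdot(\overline q_{k_1}\otimes\dots\otimes\overline q_{k_j})$ under the surjection $S(\gr Q)\to S(\gr\g)$. Here $\gr Q$ is a graded module over the polynomial ring in $x_1,\dots,x_n$, generated by the $\overline q_k$, and $\overline D_{\mathbf i}$ is given by \eqref{eq:D} with each $h_i$ replaced by $t^{\deg h_i}$.

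Let $J$ be the ideal of $S(\gr\g)$ generated by $\gr I$. By Lemma~\ref{lem:disc}, its preimage in $S(\gr Q)$ contains some $H_r(\gr Q)$. Apply Corollary~\ref{cor:growth}, with the grading of $\gr Q$ shifted by $c_1+1$. It shows that $S(\gr\g)/J$ has a polynomially bounded Hilbert function. So does its graded subalgebra $S(\gr\h)/\gr I=\gr(A/I)$. Thus $A/I$ has finite GK-dimension.
\end{proof}

\section{Growth in the graded case}\label{sec:graded}

Call a graded vector space \emph{rational} if its Hilbert series is a Laurent polynomial divided by a product of factors $1-t^k$. The next result gives part (3) of Theorem~\ref{ithm:U}.

\begin{theorem}\label{thm:integer}
Suppose that $\h=W$ or that $\g$ is of Cartan type. There is a filtration of $U_\omega(\h)$ such that, for each nonzero proper ideal $I$, the algebra $\gr(U_\omega(\h)/I)$ is rational. The GK-dimension of $U_\omega(\h)/I$ is the order of the pole of its Hilbert series at $t=1$.
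\end{theorem}

Let $\g$ be of Cartan type. Give the coordinates degree $1$, except that the contact coordinate has degree $2$, so that $\g=\bigoplus_{k\geq-2}\g_k$. Let $\mf n=\bigoplus_{k\geq k_0}\g_k$, where $k_0\geq1$. We apply Sections~\ref{sec:tensor}--\ref{sec:S} with $\mf n$ in place of $\h$. We may use the first $(V,\pi)$ in the proof of Lemma~\ref{lem:V}, graded so that $\pi$ has degree $0$, and take for $\fa_0$ a power of the ideal of the origin. Then every module and map in those sections is graded. Fix $c_0\geq3$ such that $Q$ lies in degrees $>-c_0$, and grade $S(Q)$ and $S(\g)$ by giving a generator of degree $k$ the weight $k+c_0$.

The second step below extends the rationality theorems of \cite{FKK,SST}.

\begin{lemma}\label{lem:rational}
Let $Q'$ be $Q$ or $Q\oplus Q$. Then $S(Q')/J$ is rational for every graded $\mf n$-stable ideal $J$ containing some $H_r(Q')$.
\end{lemma}

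\begin{proof}
\emph{Step 1.} Let $T$ be a graded natural module. The finite-dimensional algebra $\g_{<0}$ spans every tangent space, so its invariants in $T$ are finite-dimensional. By the graded Nakayama lemma, the graded dual of $T$ is finitely generated over $U(\g_{<0})$. Hence each graded $\g$-subquotient $L$ of $T$ is rational; write $h_L(t)$ for its Hilbert series. Also, a graded simple subquotient is bounded below, so its homogeneous endomorphisms are scalars, and it is simple by the graded density theorem. Thus $T$ has a composition series of graded submodules.

\smallskip
\noindent\emph{Step 2.} In Section~\ref{sec:tensor}, suppose that $R$ is finitely generated and connected graded, and that $F$ and $\fa$ are graded. We show by induction on $j$ that every graded submodule $M\subseteq Y^{\Sj}$ is rational. The proof of Theorem~\ref{thm:tensor} shows that $(M^+)^{\Sj}/M$ has a finite filtration by graded subquotients of modules with fewer than $j$ factors, so it is rational. It remains to treat $(M^+)^{\Sj}$, which we do by computing the graded trace of each $\sigma\in\Sj$ on $M^+$.

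A graded composition series of $T$ induces an $\Sj$-stable filtration of $Y$, for which
\[
\gr M^+=\bigoplus_{\mathbf L}F_{\mathbf L}\otimes L_1\otimes\dots\otimes L_j.
\]
Here the $L_a$ run over representatives of the isomorphism classes of composition factors, and the $F_{\mathbf L}$ are finitely generated graded $R$-modules. The element $\sigma$ permutes the summands. On a summand that it preserves, it acts by an $R$-linear automorphism of $F_{\mathbf L}$ of finite order, tensored with the permutation of the $L_a$. Its trace there is a linear combination of Hilbert series of finitely generated $R$-modules, multiplied by one factor $h_{L_a}(t^\ell)$ for each cycle of $\sigma$, where $\ell$ is the length of the cycle and $a$ belongs to it. Averaging over $\sigma$ shows that $(M^+)^{\Sj}$ is rational.

\smallskip
\noindent\emph{Step 3.} Put $S=S(Q')$. We show by induction on $r$ that all graded $(S,\mf n)$-subquotients of $(S/H_r)\otimes E$ are rational, where $E$ is any graded subquotient of a finite sum of tensor products of graded natural modules. As in the proof of Theorem~\ref{thm:Hankel}, it suffices to treat a graded submodule $M\subseteq C\otimes E$. That proof shows that $RM$ is $\fl_N$-stable, so it is rational by Step~2. It also shows that $RM/M$ is a graded subquotient of $(S/H_r)\otimes P\otimes G$, which is rational by induction. So $M$ is rational. Now take $E=\K$.
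\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integer}]
Suppose that $\g$ is of Cartan type. Filter $\h$ by the spaces $\h\cap\bigoplus_{i\leq k}\g_i$, and filter $U_\omega(\h)$ by giving the $k$-th of these weight $k+c_0$. Then $\gr\h$ is a graded subalgebra of finite codimension in $\g$, so it contains some $\mf n$. We have $\gr U_\omega(\h)=S(\gr\h)$, and $\gr I$ is a nonzero $\mf n$-stable ideal. Put $J=(\gr I)S(\g)$. By Proposition~\ref{prop:cofinal} and Lemma~\ref{lem:rational}, $S(\g)/J$ is rational. It is a polynomial ring in finitely many variables over $S(\gr\h)/\gr I$, which is therefore rational too.

For $W$, give $e_i$ degree $|i|$ and weight $|i|+c_0$, where $Q$ and $c_0$ are those for $\mathbf W_1$. Then $\gr W$ embeds with finite codimension in $\mathbf W_1\oplus\mathbf W_1$, by
\[
e_i\mapsto(e_i,0),\qquad e_{-i}\mapsto(0,-e_i)\quad(i\geq1),\qquad e_0\mapsto(e_0,-e_0).
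\]
The ideal $J$ of $S(\mathbf W_1\oplus\mathbf W_1)$ generated by $\gr I$ is stable under $W_+\oplus W_+$. The subalgebras of $U_\omega(W)$ generated by the $e_i$ with $i>0$, and with $i<0$, have infinite GK-dimension. By Theorem~\ref{thm:growth}, $I$ meets both nontrivially. So $J$ meets each copy of $S(\mathbf W_1)$ nontrivially.

By Proposition~\ref{prop:cofinal}, the preimage of $J$ in $S(Q\oplus Q)$ contains $H_r$ of each summand, for some $r$. By multilinearity in the columns and Laplace expansion, it contains $H_{2r}(Q\oplus Q)$. Lemma~\ref{lem:rational}, for the diagonal action of $W_+$, now gives rationality as before.

It remains to compare these filtrations with a filtration by generators. In the Cartan case, $\mf n/[\mf n,\mf n]$ is a trivial $\mf n$-module which is Noetherian by Theorem~\ref{thm:tensor}. So $\mf n$ is finitely generated, and an element of $\mf n$ of degree $k$ is a sum of brackets of at most $k$ generators. Lifting these generators and inducting on $k$, we find a finite-dimensional subspace $A_0\ni1$ of $U_\omega(\h)$ such that all elements of weight $\leq k$ lie in $A_0^k$. For $W$, take the span of $1,e_{-2},\dots,e_2$. Hence the GK-dimension of $U_\omega(\h)/I$ is the growth exponent of the weight filtration, which is the order of the pole at $t=1$.
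\end{proof}

\section{Applications}

\subsection{Simple graded Lie algebras}
Our first application answers the question from \cite{IS}.

\begin{corollary}\label{cor:Mathieu}
Let $\K$ be algebraically closed, and let $\mf k$ be an infinite-dimensional simple $\mathbb Z$-graded Lie algebra of polynomial growth. Then $U(\mf k)$ has just infinite GK-dimension. If $\mf k$ is not a (possibly twisted) loop algebra, then $U(\mf k)$ satisfies the ACC on two-sided ideals.
\end{corollary}

\begin{proof}
By \cite{Mathieu}, $\mf k$ is a possibly twisted loop algebra, the Witt algebra, or of Cartan type. Enveloping algebras of loop algebras have just infinite GK-dimension by \cite[Theorem~1.1]{BS}. Theorem~\ref{ithm:U} covers the other cases.
\end{proof}

The exclusion is needed, since the ACC fails for untwisted loop algebras over $\mathbb C$ \cite{PSloop}.

\subsection{Prime ideals}
The ACC for completely prime ideals of $U(W_+)$ and $U(\Vir)$ was proved in \cite{IS}. We now have the following.

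\begin{corollary}
Every ideal $I$ of $U_\omega(\h)$ or of $U(\Vir)$ is finitely generated. There are finitely many primes minimal over $I$, and $I$ contains a power of their intersection.
\end{corollary}

\begin{proof}
Finite generation is equivalent to the ACC. For the rest, it suffices to show that each ideal contains a finite product of primes containing it. A maximal counterexample is not prime, so it contains a product of two strictly larger ideals, which gives a contradiction.
\end{proof}

\subsection{Tensor fields and homology}
We end with Theorem~\ref{ithm:T}. The passage from the Noetherian property to homology is as in \cite{FKK}.

\begin{corollary}\label{cor:FKK}
Every $E\in\cC$ is a Noetherian $\h$-module, and $H_p(\h,E)$ is finite-dimensional for all $p$.
\end{corollary}

\begin{proof}
The first statement is Theorem~\ref{thm:tensor} with $R=F=\K$, $\fa=\fa_0$ and $N=1$. It applies also to $\Lambda^p\g\otimes E$, so the terms $\Lambda^p\h\otimes E$ of the Chevalley-Eilenberg complex are Noetherian $\h$-modules. The differentials are equivariant and $\h$ acts trivially on homology. A Noetherian trivial module is finite-dimensional.
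\end{proof}

\end{document}
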